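\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\av}[1]{\frac{1}{|#1|}\int_{#1}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}\par\smallskip\noindent}

\newtheorem{teo}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Assumption}{A}

\begin{document}

\title{Regularity of the singular set in the obstacle problem for Bellman and Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that blow-ups are unique at singular points of the obstacle problem for every uniformly elliptic Bellman operator with H\"older coefficients, Pucci's maximal operator included. The same holds for an Isaacs operator that is approximated by a Bellman one at the point in question. As a consequence, the singular set is locally covered by $\mathcal C^{1,\log^\varepsilon}$ manifolds, and its top stratum by $\mathcal C^{1,\mu}$ hypersurfaces. For convex operators with H\"older continuous derivative and no dependence on $x$, this is a theorem of Savin and Yu. We remove both restrictions by replacing linearization with approximation by Bellman equations.
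\end{abstract}

\section{Introduction}

This paper concerns the free boundary in the obstacle problem
\begin{equation}\label{main}
\min\left\{1-F(D^2u,x),\,u\right\}=0\qquad\text{in}\quad B_1\subset\R^d,
\end{equation}
where $d\ge2$ and $F$ is uniformly elliptic but need not be differentiable. The model is the Isaacs operator
\begin{equation}\label{isaacs}
F(M,x)=\sup_{\alpha}\inf_{\beta}\left[\tr\left(A_{\alpha,\beta}(x)M\right)+c_{\alpha,\beta}(x)\right].
\end{equation}
It is a Bellman operator when the coefficients do not depend on $\beta$. Problem \eqref{main} then describes the optimal stopping of a controlled diffusion.

A point $x_0\in\{u=0\}$ is called \emph{singular} if
\[
\liminf_{r\to0}\,r^{-d}\,|\{u=0\}\cap B_r(x_0)|=0 .
\]
We ask whether the rescalings $r^{-2}u(x_0+rx)$ have a single limit at such a point, and whether the singular points lie on $\mathcal C^1$ manifolds.

For the Laplacian, both questions were answered by Caffarelli \cite{C77,C98}; see also \cite{W,M}. Colombo, Spolaor and Velichkov \cite{CSV} obtained a logarithmic rate of convergence. Figalli and Serra \cite{FSe} obtained a H\"older rate on the top stratum, and showed that it can fail on the lower ones. These results rest on monotonicity formulas.

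For convex fully nonlinear operators, the optimal regularity of solutions and the regular part of the free boundary are treated by Lee \cite{L}. See \cite{FSh,IM} for more general problems of obstacle type.

The closest work to ours is due to Savin and Yu \cite{SY1}, with refinements in \cite{SY2}. They consider convex operators $F=F(M)$ whose derivative is H\"older continuous. They cover the top stratum of the singular set by $\mathcal C^{1,\mu}$ hypersurfaces, and the other strata by $\mathcal C^{1,\log^\varepsilon}$ manifolds. Their proof linearizes $F$ at the Hessian of the blow-up, and they point out that differentiability is essential to it.

That hypothesis excludes the basic operators of control theory. Pucci's operator $\cM^+$, for instance, fails to be differentiable at every degenerate matrix, and hence at every blow-up whose zero set contains a line. At such a matrix the tangent equation is nonlinear, and no frequency formula is available for it. Sets of codimension two or more need not be removable either: if $\Lambda>(d-1)\lambda$, then $-|x|^{1-(d-1)\lambda/\Lambda}$ solves $\cM^+(D^2v)=0$ away from the origin. To our knowledge, uniqueness of blow-ups at singular points has remained open even for $\cM^+$.

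We take up the idea, used by Pimentel \cite{P} for equations without obstacle and rooted in \cite{C89}, of approximating an Isaacs equation by a Bellman one and importing the estimates of the latter. We use it twice. First, we compare \eqref{main} with
\begin{equation}\label{bell}
\min\left\{1-G(D^2w),\,w\right\}=0,
\end{equation}
where $G$ is a Bellman operator with constant coefficients. Then we compare \eqref{bell} with Bellman equations that have no obstacle, and to which the Evans--Krylov theorem applies. Our first result is the following.

\begin{teo}[Uniqueness of blow-ups]\label{t1}
Let $u\in\mathcal C(B_1)$ be a viscosity solution to \eqref{main} and let $x_0\in B_{1/2}$ be a singular point. Suppose that A\ref{a1} holds and that A\ref{a2} holds at $x_0$; see Section \ref{s:ass}. Then there is a quadratic form $p_{x_0}\ge0$, with $F(D^2p_{x_0},x_0)=1$, such that
\[
|u(x_0+x)-p_{x_0}(x)|\le C|x|^2\,\big|\log|x|\big|^{-\varepsilon}\qquad\text{for }0<|x|\le1/4 .
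\]
Here $\varepsilon>0$ depends only on $d,\lambda,\Lambda$, and $C$ depends also on the constants $K,\gamma$ in A\ref{a2}.
\end{teo}

The assumptions hold at every point for Bellman operators with H\"older coefficients. The rate improves when the blow-up has rank one.

\begin{teo}[H\"older rate on the top stratum]\label{t2}
In Theorem \ref{t1}, suppose that $D^2p_{x_0}$ has rank one. Then
\[
|u(x_0+x)-p_{x_0}(x)|\le C|x|^{2+\mu}\qquad\text{for }|x|\le1/4,
\]
where $C$ and $\mu>0$ depend only on $d,\lambda,\Lambda,K,\gamma$.
\end{teo}

Let $\Sigma$ be the set of singular points in $B_{1/2}$. For $0\le k\le d-1$, let $\Sigma_k$ consist of those $x_0\in\Sigma$ with $\dim\ker D^2p_{x_0}=k$.

\begin{teo}[Structure of the singular set]\label{t3}
Let $u\in\mathcal C(B_1)$ be a viscosity solution to \eqref{main}. Suppose that A\ref{a1} holds and that A\ref{a2} holds at each point of $\Sigma$, with the same $K$ and $\gamma$. Then $\Sigma$ is closed in $B_{1/2}$, and:
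\begin{enumerate}
\item near each point of $\Sigma_k$, the set $\Sigma$ lies in a $k$-dimensional manifold of class $\mathcal C^{1,\log^\varepsilon}$;
\item $\Sigma_{d-1}$ lies locally in a hypersurface of class $\mathcal C^{1,\mu}$.
\end{enumerate}
\end{teo}

These statements contain the main theorem of \cite{SY1}. We do not address the finer decomposition of the strata in \cite{SY2}.

The main new ingredient is Proposition \ref{p:key}. It bounds the distance from a solution of \eqref{bell} to quadratic solutions by the \emph{decrease} of its semiconvexity constant across nearby scales. These decreases telescope, so the distances are summable over dyadic scales. The gain of convexity near the free boundary was discovered in \cite{C77}, and its use to control the approximating polynomials appears in \cite{SY1}. The exclusion of convex thin-obstacle profiles through a positive derivative follows an idea of Ros-Oton and Serra \cite{RS}.

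Section \ref{s:pre} gathers known facts and states the assumptions. Section \ref{s:app} relates \eqref{main} to \eqref{bell}, and Section \ref{s:exc} contains the main estimate. The three theorems are proved in Sections \ref{s:log}, \ref{s:top} and \ref{s:str}.

\section{Preliminaries and assumptions}\label{s:pre}

\subsection{Basic notions}

Fix $0<\lambda\le\Lambda$. For a symmetric matrix $M$, let $|M|$ be its operator norm. Let $\cM^+(M)$ and $\cM^-(M)$ be the supremum and the infimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$. An operator $G$ is \emph{elliptic} if
\[
\cM^-(M-N)\le G(M)-G(N)\le\cM^+(M-N).
\]
A \emph{Bellman operator} is a convex elliptic operator with $G(0)=0$. When no operator is named, \emph{subsolution} means $\cM^+(D^2z)\ge0$ and \emph{supersolution} means $\cM^-(D^2z)\le0$, in the viscosity sense. Constants are \emph{universal} if they depend only on $d,\lambda,\Lambda$. We write $u_r(x):=r^{-2}u(rx)$.

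We use the following facts, in any pair of concentric balls. For (F1)--(F6), see \cite{CC,CIL,CCKS}. For (F7), see \cite{L,FSh}.

\begin{itemize}
\item[(F1)] If $\cM^-(D^2z)\le C_0$ and $\cM^+(D^2z)\ge-C_0$ in $B_1$, then $z$ has interior H\"older estimates. They hold up to the boundary if the boundary values are H\"older continuous. If $z\geq0$, then $\sup_{B_{3/4}}z\le C(z(0)+C_0)$.
\item[(F2)] There is a universal $\varepsilon_0\in(0,1)$ such that nonnegative supersolutions in $B_1$ satisfy $\|z\|_{L^{\varepsilon_0}(B_{1/2})}\le C\inf_{B_{1/2}}z$.
\item[(F3)] For every $q>0$, subsolutions in $B_1$ satisfy $\sup_{B_{1/2}}z\le C_q\|z^+\|_{L^q(B_1)}$. By sup-convolution, this includes bounded upper semicontinuous subsolutions.
\item[(F4)] Let $z\ge0$ be a supersolution in $B_1^+:=B_1\cap\{x_d>0\}$. Suppose that $z\ge1$ on a ball of radius $\rho$ in $B_1^+$, or that $z$ is continuous up to $B_\rho\cap\{x_d=0\}$ and $z\ge1$ there. Then $z\ge c_\rho x_d$ in $B_{1/2}^+$. This follows from (F2) and the usual radial barrier.
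\item[(F5)] If $H$ is a Bellman operator and $H(D^2v)=0$ in $B_1$, then $\|v\|_{\mathcal C^{2,\bar\gamma}(B_{1/2})}\le C\|v\|_{L^\infty(B_1)}$, with $\bar\gamma$ and $C$ universal. Directional derivatives of $v$ are both sub- and supersolutions.
\item[(F6)] For uniformly elliptic operators independent of $x$, comparison holds and the Dirichlet problem in a ball is solvable. Inequalities satisfied a.e.\ by $\mathcal C^{1,1}$ functions hold in the viscosity sense. Viscosity inequalities are stable under uniform and half-relaxed limits.
\item[(F7)] If $G$ is a Bellman operator, \eqref{bell} is solvable in a ball for continuous nonnegative boundary values. Solutions in $B_1$ satisfy $G(D^2w)=\chi_{\{w>0\}}$ a.e., and $\|D^2w\|_{L^\infty(B_{1/2})}\le C(1+\|w\|_{L^\infty(B_1)})$.
\end{itemize}

Given a Bellman operator $G$, let $\cQ_G$ be the set of quadratic forms $p=\frac12x\cdot Ax$ with $G(A)=1$. No sign is imposed on $A$, but its largest eigenvalue is at least $1/(d\Lambda)$. We define the \emph{excess} and the \emph{convexity defect} by
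\begin{align*}
h(w,r)&:=\min_{p\in\cQ_G}\av{B_1}|w_r-p|,\\
m(w,r)&:=\min\left\{m\ge0\;:\;w+\tfrac m2|x|^2\text{ is convex in }B_r\right\}.
\end{align*}
If $p^r$ attains the first minimum, the equivalence of norms on quadratic forms gives
\begin{equation}\label{drift}
|D^2p^r-D^2p^{r/2}|\le C\big(h(w,r)+h(w,r/2)\big).
\end{equation}
Set $\delta^2_yw(x):=|y|^{-2}\big(w(x+y)+w(x-y)-2w(x)\big)$. If $w\in\mathcal C^{1,1}$ and $|e|=1$, then for a.e.\ $x$
\begin{equation}\label{tent}
\delta^2_{e/4}w(x)=16\int_{-1/4}^{1/4}\left(\tfrac14-|t|\right)w_{ee}(x+te)\,dt ,
\end{equation}
and the weight has total mass one.

\begin{Lemma}\label{l:diff}
Let $w$ solve \eqref{bell} in a ball $B$. Wherever $\delta^2_yw$ is defined, the following hold.
\begin{enumerate}
\item We have $\delta_y^2w\ge0$ on $\{w=0\}$, and $(\delta_y^2w)^-$ is a subsolution.
\item For $t>0$, we have $G\big(D^2(w-t\delta^2_yw)\big)\ge1$ in $\{w>0\}$.
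\end{enumerate}
Moreover, if $B=B_2$, $m:=m(w,1)>0$ and $\psi_e:=\min\{m+w_{ee},m\}$, then
\begin{equation}\label{gain}
m(w,1/2)\le m-c\,m\inf_{|e|=1}\Big(\frac1m\int_{B_{1/2}}\psi_e\Big)^{1/\varepsilon_0}.
\end{equation}
\end{Lemma}

\begin{proof}
The first claim follows from $w\ge0$. For a.e.\ $x\in\{w>0\}$, the matrices $M=D^2w(x)$ and $M_\pm=D^2w(x\pm y)$ satisfy $G(M)=1$ and $G(M_\pm)\le1$. By convexity, $\cM^-\big(\frac12(M_++M_-)-M\big)\le0$. Hence $\delta^2_yw$ is a supersolution in $\{w>0\}$, an open set that contains $\{\delta^2_yw<0\}$. This proves 1.

Let $s=t/|y|^2$ and $X=(1+2s)M-sM_+-sM_-$. Then $M$ is a convex combination of $X$ and $M_\pm$, so $1\le(G(X)+2s)/(1+2s)$. This proves 2.

Finally, apply (F2) to $m-(\delta^2_{te}w)^-$ and let $t\to0$. We get $\psi_e\ge c\|\psi_e\|_{L^{\varepsilon_0}(B_{1/2})}$ a.e.\ in $B_{1/2}$. Since $0\le\psi_e/m\le1$ and $w_{ee}\ge\psi_e-m$, this gives \eqref{gain}.
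\end{proof}

The next fact is well known; compare \cite{L,FSh}.

\begin{Lemma}\label{l:wedge}
Let $\nu_1,\nu_2$ be linearly independent unit vectors and $W:=\{x\cdot\nu_1\le0,\ x\cdot\nu_2\le0\}$. If $z$ is a positive supersolution in $B_\rho\setminus W$, there are $c,\sigma>0$ such that $z(t\nu_1)\ge ct^{1-\sigma}$ for small $t>0$.
\end{Lemma}

\begin{proof}
Let $a(r)$ be the infimum of $z/(x\cdot\nu_1)$ in $B_r\cap\{x\cdot\nu_1>0\}$. It is positive for $r\le\rho/2$, by (F4). Take a unit vector $\zeta\perp\nu_1$ with $\zeta\cdot\nu_2>0$. We have $z\ge a(r)r/4$ in $B_{r/4}(r\nu_1/2)$. Applying (F2) along a chain of balls in $B_r\setminus W$, we find $c_1>0$, independent of $r$, with $z\ge c_1a(r)r$ in $B_{c_1r}(r\zeta/2)$.

Therefore the nonnegative supersolution $z-a(r)\,x\cdot\nu_1$ is at least $c_1a(r)r/2$ on a ball of radius $c_1r/8$ inside the half-ball. By (F4), $a(r/2)\ge(1+c_2)a(r)$. Iteration ends the proof.
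\end{proof}

\subsection{Standing assumptions}\label{s:ass}

\begin{Assumption}[Ellipticity]\label{a1}
The operator $F$ is continuous, and $F(\cdot,x)$ is elliptic for every $x\in B_1$.
\end{Assumption}

\begin{Assumption}[Proximity to a Bellman operator at $x_0$]\label{a2}
There are a Bellman operator $G$ and constants $K>0$, $\gamma\in(0,1]$ such that, for all $M$ and all $x\in B_1$,
\[
|F(M,x)-G(M)|\le K|x-x_0|^\gamma(1+|M|).
\]
\end{Assumption}

For \eqref{isaacs}, A\ref{a2} holds if $|A_{\alpha,\beta}(x)-\bar A_\alpha|+|c_{\alpha,\beta}(x)|\le C|x-x_0|^\gamma$ uniformly in $\alpha,\beta$. This is of the same type as the smallness regime used in \cite{P} for pointwise $\mathcal C^{2,\gamma}$ estimates. The operator need not be convex at any point other than $x_0$.

From now on we translate $x_0$ to the origin and assume $u(0)=0$. For $r\le1/4$, the function $u_r$ solves an obstacle problem in $B_2$. Its operator differs from $G$ by at most $\kappa(1+|M|)$, where $\kappa:=K(2r)^\gamma$. Consequently
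\[
\cM^-(D^2u_r)\le1+\kappa\ \text{ in }B_2,\qquad\cM^+(D^2u_r)\ge1-\kappa\ \text{ in }\{u_r>0\}.
\]
At contact points, every test function from above has nonnegative Hessian. So (F1) applies, and
\begin{equation}\label{growth}
0\le u(x)\le C|x|^2\qquad\text{in }B_{1/4}.
\end{equation}
When $\kappa\le1/2$, the H\"older norm of $u_r$ in $\overline B_1$ is universally bounded. In that case, comparison with a paraboloid also gives nondegeneracy:
\begin{equation}\label{nondeg}
u_r(y)>0,\quad B_\rho(y)\subset B_2\quad\Longrightarrow\quad\sup_{B_\rho(y)}u_r\ge c\rho^2 .
\end{equation}

\section{Approximation by a Bellman obstacle problem}\label{s:app}

The first proposition adapts the First Approximation Lemma of \cite{P} to the presence of an obstacle.

\begin{Proposition}[Approximation Lemma]\label{p:app}
Suppose A\ref{a1} and A\ref{a2} hold, and $\kappa\le\min\{1,\lambda\}/2$. Let $w$ solve \eqref{bell} in $B_1$ with $w=u_r$ on $\partial B_1$. There are universal $C$ and $\theta\in(0,1)$ such that $\|u_r-w\|_{L^\infty(B_1)}\le C\kappa^\theta$.
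\end{Proposition}

\begin{proof}
By (F1), $u_r$ and $w$ are universally bounded in $\mathcal C^a(\overline B_1)$ for some universal $a>0$. Given $\rho\in(0,1)$, we thus have $|u_r-w|\le C_1\rho^a$ outside $B_{1-\rho}$. By (F7), $|D^2w|\le C\rho^{-2}$ in $B_{1-\rho}$.

The operators $G^\pm(M):=G(M)\pm\kappa(1+|M|)$ are uniformly elliptic. We have $G^-(D^2u_r)\le1$ in $B_1$ and $G^+(D^2u_r)\ge1$ in $\{u_r>0\}$. Set
\[
b(x):=C_1\rho^a+C_2\kappa\rho^{-2}(1-|x|^2).
\]
For a large universal $C_2$, a.e.\ in $B_{1-\rho}$,
\[
G^+(D^2(w+b))\le1,\qquad\text{and}\qquad G^-(D^2(w-b))\ge1\ \text{ where }w>0 .
\]
Note that $\{u_r>w+b\}\subset\{u_r>0\}$ and $\{u_r<w-b\}\subset\{w>0\}$. By comparison, neither set meets $B_{1-\rho}$. Hence $|u_r-w|\le C(\rho^a+\kappa\rho^{-2})$, and we take $\rho=\kappa^{1/(2+a)}$.
\end{proof}

The approximating solution need not vanish at the origin. We therefore need the almost convexity estimate of \cite{C77,L} on a finite range of scales.

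\begin{Lemma}\label{l:conv}
There are universal $C,\varepsilon>0$ such that, if $w$ solves \eqref{bell} in $B_1$ and $w(0)\le4^{-J}$, then
\[
m(w,2^{-j})\le Cj^{-\varepsilon}\qquad\text{for }1\le j\le J/2 .
\]
\end{Lemma}

\begin{proof}
Let $\tilde w:=w_{2^{-j}}$ and $m:=m(\tilde w,1)=m(w,2^{-j})$. By (F1) and (F7), we have $|D^2\tilde w|\le C$ and $\tilde w\le C(2^{-J}+|x|^2)$ in $B_1$.

Suppose $m\ge C_12^{-J}$, with $C_1$ large, and let $\rho=c\sqrt m\le 1/4$, with $c$ small. In $B_\rho$ we have $\delta^2_{e/4}\tilde w\ge-32\tilde w\ge-m/2$. Integrating \eqref{tent} over $B_\rho$ gives
\[
\int_{B_{1/2}}(m+\tilde w_{ee})\ge c\,m^{1+d/2}.
\]
Since $0\le m+\tilde w_{ee}\le C$, we have $\psi_e\ge cm(m+\tilde w_{ee})$. Then \eqref{gain} yields $m(w,2^{-j-1})\le m-cm^q$, with $q=1+(1+d/2)/\varepsilon_0$.

The sequence $m(w,2^{-j})$ is nonincreasing, and it obeys this recursion until it falls below $C_12^{-J}$. The lemma follows with $\varepsilon=1/(q-1)$.
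\end{proof}

Next we show that the excess at a singular point is small, in a uniform way. The argument follows \cite{C98}.

\begin{Proposition}\label{p:flat}
Suppose A\ref{a1} and A\ref{a2} hold and the origin is singular. For every $\delta>0$ there is $r_\delta>0$, depending only on $\delta,d,\lambda,\Lambda,K,\gamma$, such that $h(u,r)\le\delta$ for $r\le r_\delta$.
\end{Proposition}

\begin{proof}
Call $r$ \emph{thick} if $\{u=0\}\cap B_r$ contains a ball of radius $r/3$. The Hessians of elements of $\cQ_G$ are bounded away from zero. Hence $h(u,r)\ge\delta_*$ for thick $r$, with $\delta_*>0$ universal. We may assume $\delta<\delta_*$.

We claim that there are $r_\delta,s_\delta>0$ with this property: if $u(0)=0$, $r\le r_\delta$ and $h(u,r)>\delta$, then $[s_\delta r,r/2]$ contains a thick radius. The claim can be iterated, and it then gives the contact set positive lower density at the origin. So it implies the proposition.

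If the claim fails, there are solutions $u^k$, operators $F_k,G_k$ and radii $r_k\to0$ such that $h(u^k,r_k)>\delta$ and no radius in $[r_k/k,r_k/2]$ is thick. Along a subsequence, $G_k\to G$ and $u^k_{r_k}\to U$ locally uniformly. The limit solves \eqref{bell} in $\R^d$, with $0\le U\le C|x|^2$. Lemma \ref{l:conv}, applied to $U_R$ with $R\to\infty$, shows that $U$ is convex. Let $Z:=\{U=0\}$.

If $Z$ has empty interior, it is a null set and $G(D^2U)=1$ in $\R^d$. By (F5) and the quadratic growth, $U\in\cQ_G$. Then $h(u^k,r_k)\to0$, which is false.

So $Z$ has an interior point $-e$. Near the origin and outside $Z$, the derivative $\partial_eU$ is a supersolution, and
\[
\partial_eU(x)\ge U(x)-U(x-e)=U(x)>0 .
\]
Since $|DU(x)|\le C|x|$, Lemma \ref{l:wedge} shows that $Z$ cannot have two distinct supporting hyperplanes at the origin. Thus the tangent cone of $Z$ at the origin contains a half-space. For some $s\in(0,1/2)$, the interior of $Z\cap B_s$ then contains a closed ball of radius $s/3$. By \eqref{nondeg}, $u^k_{r_k}$ vanishes on that ball for large $k$. So $sr_k$ is thick, a contradiction.
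\end{proof}

\section{Estimates for the excess}\label{s:exc}

This section deals only with \eqref{bell}. Set $\omega(r):=r^2(1+|\log r|)$. We say that a function is convex \emph{along} a subspace if it is convex on every translate of that subspace. We begin with a removability result.

\begin{Lemma}\label{l:rem}
Let $H$ be a Bellman operator and $L\subsetneq\R^d$ a subspace. Let $V$ be upper semicontinuous in $\R^d$, convex along $L$ and nonnegative on $L$, with $|V(x)|\le C\omega(|x|)$. Suppose that $H(D^2V)\ge0$ outside $Z:=L\cap\{V=0\}$.

If $L$ is a hyperplane, suppose also that $V$ is locally Lipschitz, that $H(D^2V)\le0$ in $\R^d$, and that $V$ is concave along a vector $\nu\notin L$.

Then $H(D^2V)\ge0$ in $\R^d$.
\end{Lemma}

\begin{proof}
The set $Z$ is closed and convex, and contains the origin. Let $S$ be its linear span. Define
\[
\phi(x):=\operatorname{dist}(x,S)^a,\qquad a:=\begin{cases}1-\lambda/(2\Lambda)&\text{if }\dim S\le d-2,\\1&\text{if }\dim S=d-1.\end{cases}
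\]
In both cases $\cM^-(D^2\phi)\ge0$ outside $S$. Fix $\tau>0$. The function $V+\tau\phi$ is a subsolution for $H$ outside $S$. The same is true on $S\setminus Z$, where any test function from above also touches $V$.

It suffices to show that no smooth function touches $V+\tau\phi$ from above at a point of $Z$, since we can then let $\tau\to0$. Suppose that one does, at $\bar x\in Z$.

\step{1}
Assume $\dim S\le d-2$, and take a unit vector $e\perp S$. Then $V(\bar x+te)\le Ct-\tau t^a$ for small $t>0$. By convexity along $S$,
\[
-C\omega(t)\le V(t\bar x+te)\le tV(\bar x+te)+(1-t)V(te)\le C\omega(t)-\tau t^{1+a}.
\]
As $a<1$, this is impossible for small $t$.

\step{2}
Assume now $S=L=\{x_d=0\}$, and normalize $\nu\cdot e_d=1$. For $x'\in Z$, define
\[
g_\pm(x'):=\lim_{s\downarrow0}\frac{V(x'\pm s\nu)}{s},\qquad g:=g_++g_- .
\]
The limits exist and are finite, since $V$ is Lipschitz and concave along $\nu$. Concavity also gives
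\begin{equation}\label{gpm}
V(x'\pm s\nu)\le s\,g_\pm(x')\quad\text{for }s\ge0,\qquad g\le0 .
\end{equation}
The functions $g_\pm$ are convex on $Z$, hence continuous in its interior relative to $L$. This interior is nonempty because $S=L$.

The test function at $\bar x$ forces $g(\bar x)\le-2\tau$. So the nonpositive convex function $g$ is negative in the interior of $Z$. On the other hand, $g(0)=0$ by the growth condition. Hence the origin is a boundary point of $Z$, and $Z\subset L\cap\{x\cdot\zeta\le0\}$ for some unit vector $\zeta\in L$.

\step{3}
Fix $e$ in the interior of $Z$. Outside $Z$ we have $H(D^2V)=0$, so $z:=-\partial_eV$ is a supersolution there. Convexity along $e$ gives
\[
z(x)\ge V(x)-V(x+e).
\]
Write $x=x'\pm s\nu$, with $x'\in L$ and $s=|x_d|$, and let $x\to0$. By \eqref{gpm},
\[
V(x+e)\le s\,g_\pm(x'+e)=s\,(g_\pm(e)+o(1)).
\]
With $\rho=|x'|+s$, concavity along $\nu$ and $V(x')\ge0$ give
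\[
V(x)\ge\frac s\rho\,V(x'\pm\rho\nu)\ge-o(1)\,s .
\]
Setting $b:=(g_+(e)-g_-(e))/2$, we conclude that
\[
z(x)+bx_d\ge\tfrac14|g(e)|\,|x_d|\qquad\text{for small }x\notin Z .
\]
By (F2), the supersolution $z+bx_d$ is positive at all such points.

Now $Z$ lies in the wedge with normals $\nu_{1,2}=(\zeta\pm e_d)/\sqrt2$. By Lemma \ref{l:wedge}, $z(t\nu_1)\ge ct^{1-\sigma}$ for small $t$. But convexity along $e$ and the growth of $V$ imply $|z(x)|\le C\omega(|x|)/|x|$. This contradiction ends the proof.
\end{proof}

We come to the main estimate.

\begin{Proposition}\label{p:key}
There is a universal integer $N\ge1$ with the following property. Let $w$ solve \eqref{bell} in $B_{2^{N+1}}$. If $h(w,1)\le1/N$ and $h(w,2^j)\le2h(w,1)$ for all integers $|j|\le N$, then
\[
h(w,1)\le N\left(m(w,2^N)-m(w,2^{-N})\right).
\]
\end{Proposition}

\begin{proof}
Suppose that the statement fails for $N=k$, for every $k$, with solutions $w_k$ and operators $G_k$. Write $h_k:=h(w_k,1)$ and $m_k:=m(w_k,2^k)$. Then
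\begin{equation}\label{contra}
0<h_k\le1/k,\qquad m_k-m(w_k,2^{-k})<h_k/k .
\end{equation}
We pass to subsequences freely. Constants below may depend on the sequence, but not on $k$.

\step{1}
We first choose the polynomials. Let $p_k=\frac12x\cdot A_kx$ attain the minimum defining $h_k$. Testing $D^2w_k\ge-m_kI$ against a fixed bump function in $B_1$, we find
\begin{equation}\label{Ak}
A_k\ge-(m_k+Ch_k)I .
\end{equation}
We may assume that one of the following holds:
\[
\text{(I)}\quad m_k\ge\eta h_k\ \text{ for some fixed }\eta>0;\qquad\qquad\text{(II)}\quad m_k/h_k\to0 .
\]
In case (II) we modify $p_k$. After rotations, $A_k$ is diagonal, with entries $a_k^1\le\dots\le a_k^d$. By \eqref{Ak} and $a_k^d\ge1/(d\Lambda)$, there is $n\in\{0,\dots,d-1\}$ such that $a_k^i=O(h_k)$ for $i\le n$, and $a_k^i/h_k\to\infty$ for $i>n$. We replace the first $n$ entries by zero, and change the last one by $O(h_k)$ to restore $G_k(A_k)=1$.

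Let $L$ be the span of $e_1,\dots,e_n$. The new $p_k$ is nonnegative, vanishes on $L$ and is constant along $L$. Moreover, $p_k/h_k\to\infty$ locally uniformly outside $L$.

\step{2}
In both cases, define
\[
v_k:=\frac{w_k-p_k}{h_k},\qquad H_k(M):=\frac{G_k(A_k+h_kM)-1}{h_k}.
\]
The $H_k$ are Bellman operators, and they converge locally uniformly to a Bellman operator $H$. We have $H_k(D^2v_k)\le0$, with equality in $\{w_k>0\}$. The hypothesis on the excess, \eqref{drift} and (F3) give
\begin{equation}\label{vk}
\av{B_r}|v_k|\le C\omega(r),\qquad \inf_{B_r}v_k\ge-C\omega(r),\qquad\text{for }2^{-k}\le r\le2^{k-1}.
\end{equation}
Let $E_k$ be a subgradient of $H_k$ at $0$. Then $\lambda I\le E_k\le\Lambda I$ and $\tr(E_kD^2v_k)\le0$. By the compactness of superharmonic functions, $v_k\to v$ in $L^1_{loc}(\R^d)$.

We shall prove that
\begin{equation}\label{goal}
v\text{ agrees a.e.\ with a solution of }H(D^2v)=0\text{ in }\R^d .
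\end{equation}
This leads to a contradiction. Indeed, (F3), (F5) and \eqref{vk} with $r\to\infty$ show that $v$ is a polynomial of degree at most two. By \eqref{vk} with $r\to0$, it is a quadratic form. Choose $t_k\to0$ such that $H_k(D^2v+2t_kI)=0$. Then $p_k+h_k(v+t_k|x|^2)\in\cQ_{G_k}$, and the definition of $h_k$ gives
\[
1\le\av{B_1}\big|v_k-v-t_k|x|^2\big|\longrightarrow0 .
\]

\step{3}
We prove \eqref{goal} in case (I). Fix $R\ge1$ and take $k$ large. By \eqref{contra}, $m(w_k,2^{-k})>0$, and there are $x_k,y_k$ with $x_k\pm y_k\in B_{2^{-k}}$ such that
\[
\Psi_k:=m_k+\delta^2_{y_k}w_k\qquad\text{satisfies}\qquad\Psi_k(x_k)\le2h_k/k .
\]
By Lemma \ref{l:diff}, $\min\{\Psi_k,m_k\}$ is a nonnegative supersolution in $B_{4R}$. By (F2), its $L^{\varepsilon_0}(B_{2R})$ norm is $o(h_k)$. Since $m_k\ge\eta h_k$, it follows that
\begin{equation}\label{meas}
\Psi_k/h_k\to0\quad\text{in measure in }B_{2R}.
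\end{equation}

Let $C_R$ be such that $v_k\ge-C_R$ in $B_{2R}$. On $\{w_k=0\}\cap B_{2R}$ we have $\Psi_k\ge m_k$ and, by \eqref{Ak},
\[
v_k=-p_k/h_k\le2R^2(m_k/h_k+C).
\]
Using $m_k\ge\eta h_k$ again, we fix $t>0$, independent of $k$, such that $v_k-t\Psi_k/h_k<-C_R$ on this set. Define
\[
W_k:=\max\left\{v_k-t\Psi_k/h_k,\,-C_R\right\}.
\]
This function is constant near the contact set. In $\{w_k>0\}$ it is a subsolution for $H_k$, by the second part of Lemma \ref{l:diff}. Thus $H_k(D^2W_k)\ge0$ in all of $B_{2R}$. Moreover, $W_k\le v_k$.

Let $f_k$ solve the Bellman equation $H_k(D^2f_k)=0$ in $B_R$, with $f_k=W_k$ on $\partial B_R$. By comparison, $W_k\le f_k\le v_k$. So $f_k$ is bounded in $L^1(B_R)$, and $f_k\to v$ in measure by \eqref{meas}. By (F3) and (F5), $f_k$ converges locally uniformly to a solution for $H$. As $R$ is arbitrary, \eqref{goal} follows.

\step{4}
We turn to case (II). Since $p_k\ge0$, we have $w_k>0$ wherever $v_k>0$. So $v_k^+$ is a subsolution for $H_k$. By (F3) and \eqref{vk}, $|v_k|\le C\omega(r)$ in $B_r$, for $2^{-k}\le r\le2^{k-1}$.

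On the contact set $p_k/h_k=-v_k$, which is locally bounded. Hence the contact sets eventually avoid each compact subset of $\R^d\setminus L$. Outside $L$, then, $v_k\to v$ locally uniformly and $H(D^2v)=0$.

Let $V$ be the upper half-relaxed limit of $v_k$. Then $V=v$ outside $L$, and $|V(x)|\le C\omega(|x|)$. Since $V^+$ is a subsolution for $H$, so is $V$ at every point where $V>0$. Also $V\ge0$ on $L$, because $v_k=w_k/h_k$ there. Finally, $v_k+\frac{m_k}{2h_k}|x|^2$ is convex along $L$ in $B_{2^k}$. Therefore $V$ is convex along $L$.

Suppose that $L=\{x_d=0\}$. Let $b_k:=e_d\cdot E_ke_d\ge\lambda$ and $\nu_k:=E_ke_d/b_k$. The matrix $E_k-b_k\nu_k\otimes\nu_k$ is nonnegative and has range in $L$. So $\tr(E_kD^2v_k)\le0$ implies
\[
\partial^2_{\nu_k\nu_k}v_k\le Cm_k/h_k\to0 .
\]
The functions $v_k$ are thus locally bounded, uniformly semiconvex along $L$ and uniformly semiconcave along $\nu_k$. Hence they are locally equi-Lipschitz, and converge locally uniformly to $V$. It follows that $V$ is locally Lipschitz, satisfies $H(D^2V)\le0$, and is concave along $\nu:=\lim\nu_k\notin L$.

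For every $n$, Lemma \ref{l:rem} now gives $H(D^2V)\ge0$ in $\R^d$.

\step{5}
It remains to deduce \eqref{goal} in case (II). Let $v^\sigma$ be a standard mollification of $v$. Jensen's inequality, applied to $H_k(D^2v_k)\le0$, gives in the limit $H(D^2v^\sigma)\le0$. So $V-v^\sigma$ is a subsolution, and it tends to zero in $L^1_{loc}$ as $\sigma\to0$. By (F3), $V\le v^\sigma+o(1)$ on $\overline B_R$.

Let $f^\sigma$ solve $H(D^2f^\sigma)=0$ in $B_R$, with boundary values $v^\sigma$. By comparison, $V-o(1)\le f^\sigma\le v^\sigma$. Thus the $f^\sigma$ are bounded and converge to $v$ in $L^1(B_R)$. By (F5), this proves \eqref{goal}.
\end{proof}

Now we sum over dyadic scales.

\begin{Proposition}\label{p:sum}
Let $w$ solve \eqref{bell} in $B_1$, and write $h_j:=h(w,2^{-j})$ and $m_j:=m(w,2^{-j})$. Suppose that $h_j\le\xi\le1/N$ for $1\le j\le J$. Then, for every integer $2\le l\le J/2$,
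\[
\sum_{l\le j\le J/2}h_j\le C\left(m_{\lfloor l/2\rfloor}+2^{-l/(2N)}(m_1+\xi)\right),
\]
where $C$ is universal.
\end{Proposition}

\begin{proof}
Let $\mathcal I:=\{N+1,\dots,J-N\}$. For $k\in\mathcal I$, set $d_k:=m_{k-N}-m_{k+N}\ge0$. By Proposition \ref{p:key}, either $h_k\le Nd_k$, or $h_k<h_{k'}/2$ for some $k'$ with $|k'-k|\le N$.

Start at $j\le J/2$ and pass from $k$ to $k'$ for as long as $k\in\mathcal I$ and the first alternative fails. The excess doubles at each step, so the process stops. It takes at least $|k-j|/N$ steps to reach $k$, and at least $(j-N)/N$ steps to leave $\mathcal I$. Hence
\[
h_j\le N\sum_{k\in\mathcal I}2^{-|k-j|/N}d_k+2^{1-j/N}\xi .
\]
Sum over $l\le j\le J/2$. By telescoping, the indices $k\ge\lfloor l/2\rfloor+N$ contribute at most $Cm_{\lfloor l/2\rfloor}$. The others contribute at most $C2^{-l/(2N)}m_1$.
\end{proof}

\section{Logarithmic estimates at singular points}\label{s:log}

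From here on, $C$ and $c$ may also depend on $K$ and $\gamma$. The origin is a singular point, and we set
\[
\mathcal E_i:=h(u,2^{-i}),\qquad T_i:=\sum_{n\ge i}\mathcal E_n .
\]
For a large integer $I$, let $w^I$ be the solution given by Proposition \ref{p:app} with $r=2^{-I}$. Let $J=J(I):=\lfloor\theta\gamma I/4\rfloor$. Then $\|u_{2^{-I}}-w^I\|_{L^\infty(B_1)}\le C16^{-J}$. Therefore $w^I(0)\le4^{-J}$, and
\begin{equation}\label{block}
\left\|u_{2^{-I-j}}-w^I_{2^{-j}}\right\|_{L^\infty(B_1)}\le C4^{-J}\qquad\text{for }0\le j\le J .
\end{equation}
So a single Bellman solution tracks $u$ over a number of scales proportional to $I$. This is what allows a logarithmic estimate to be transferred to $u$.

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{p:flat} and \eqref{block}, $h(w^I,2^{-j})\le1/N$ for $1\le j\le J$, once $I$ is large. Apply Proposition \ref{p:sum} with $l=\lceil J/4\rceil$, and bound the convexity defects by Lemma \ref{l:conv}. Using \eqref{block} again, we obtain
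\[
\sum_{J/4\le j\le J/2}\mathcal E_{I+j}\le CJ^{-\varepsilon}+CJ4^{-J}\le CI^{-\varepsilon}.
\]
Let $b:=1+\theta\gamma/64$. For every large $i$, the interval $[i,bi]$ is contained in $[I+J/4,I+J/2]$ for some $I\ge i/2$. Thus $\sum_{i\le n\le bi}\mathcal E_n\le Ci^{-\varepsilon}$. Summing along $i,bi,b^2i,\dots$ gives
\begin{equation}\label{tail}
T_i\le Ci^{-\varepsilon}.
\end{equation}
By \eqref{drift}, the minimizing polynomials converge to some $p\in\cQ_G$, and $\|u_{2^{-i}}-p\|_{L^1(B_1)}\le CT_i$. In particular, $p\ge0$.

Both $p-w^i$ and $(w^i-p)^+$ are subsolutions, the latter because $p\geq0$. So (F3) and Proposition \ref{p:app} yield
\begin{equation}\label{sup}
\left\|u_{2^{-i-1}}-p\right\|_{L^\infty(B_1)}\le C\left(T_i+2^{-\theta\gamma i}\right).
\end{equation}
Together with \eqref{tail}, this proves the theorem for small $|x|$. The remaining range follows from \eqref{growth} and the bound $0\le D^2p\le\lambda^{-1}I$.
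\end{proof}

\section{H\"older estimates on the top stratum}\label{s:top}

When the blow-up vanishes on a hyperplane, the convexity defect decays faster. The reason is that supersolutions propagate lower bounds from flat discs.

\begin{Lemma}\label{l:top}
For every $\eta\in(0,1)$ there are $\xi_\eta>0$ and an integer $l_\eta$, depending only on $\eta,d,\lambda,\Lambda$, with the following property. Let $p=\frac a2x_d^2\in\cQ_G$, let $w$ solve \eqref{bell} in $B_1$, and let $0<\xi\le\xi_\eta$. If
\[
|w-p|\le\xi r^2\quad\text{in }B_r,\qquad\text{for }2^{-l_\eta}\le r\le1,
\]
then $m(w,1/2)\le C\xi$, with $C$ universal, and $m(w,2^{-l_\eta})\le\eta\xi$.
\end{Lemma}

\begin{proof}
Note that $1/\Lambda\le a\le1/\lambda$. If $x\in B_{3/4}$ and $|x_d|\ge C\sqrt\xi$, then $w>0$ in $B_{|x_d|/4}(x)$, and (F5) gives $|D^2w(x)-D^2p|\le C\xi/x_d^2$. At the other points of $B_{3/4}$ we have $|D^2w|\le C$. So $(w_{ee})^-\le C\xi/x_d^2$ a.e.\ in $B_{3/4}$, for every unit vector $e$.

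Apply (F3) with $q=1/4$ to $(\delta^2_{te}w)^-$, and let $t\to0$. Since $x_d^{-2}\in L^{1/4}(B_1)$, we get $m(w,1/2)\le C\xi$.

Now let $\rho:=\sqrt\eta/8$. Take $j\ge1$ with $2^{-j}\rho\ge2^{-l_\eta}$, and set $\tilde w:=w_{2^{-j}}$. Suppose that $m:=m(\tilde w,1)\ge\eta\xi$. We claim that, for every unit vector $e$,
\begin{equation}\label{claim}
\int_{B_{1/2}}\psi_e\ge c_\eta m,\qquad\text{where }\psi_e=\min\{m+\tilde w_{ee},m\}.
\end{equation}
In $\Omega:=B_{1/2}\cap\{x_d>1/16\}$ we have $|D^2\tilde w-D^2p|\le C_1\xi$, by (F5). If $p_{ee}\ge C_1\xi$, then $\psi_e=m$ in $\Omega$, and \eqref{claim} holds.

Otherwise $|e\cdot e_d|\le1/8$, provided $\xi_\eta$ is small, and $|\tilde w_{ee}|\le2C_1m/\eta$ in $\Omega$. Hence
\begin{equation}\label{psi}
\psi_e\ge c_\eta(m+\tilde w_{ee})\qquad\text{in }\Omega .
\end{equation}
On the disc $B_\rho\cap\{x_d=0\}$ we have $\tilde w\le\xi\rho^2\le m/64$, so $\delta^2_{e/4}\tilde w\ge-m/2$ there. Apply (F4) to the nonnegative supersolution $m-(\delta^2_{e/4}\tilde w)^-$ in $B_{3/4}^+$. We get
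\[
m+\delta^2_{e/4}\tilde w\ge c_\eta m\qquad\text{in }B_{1/64}(e_d/8).
\]
For $x$ in this ball and $|t|\le1/4$, the point $x+te$ lies in $\Omega$. Integrating \eqref{tent} over the ball and using \eqref{psi}, we obtain \eqref{claim}.

By \eqref{gain}, $m(w,2^{-j-1})\le(1-c_\eta)\,m(w,2^{-j})$. Starting from $C\xi$, the defect thus falls below $\eta\xi$ after a number of steps that depends only on $\eta,d,\lambda,\Lambda$. We choose $l_\eta$ accordingly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
After a rotation, $p=\frac a2x_d^2$. Let $\eta\in(0,1)$, to be fixed below. Choose an integer $l\ge2l_\eta$ with $2^{-l/(2N)}\le\eta$. The constants $C$ and $c$ in this proof do not depend on $\eta$.

For large $i$, take $I=i+1$ and $J=J(I)$. By \eqref{block} and \eqref{sup},
\[
|w^I-p|\le\xi r^2\quad\text{in }B_r\quad\text{for }2^{-J}\le r\le1,\qquad\xi:=C\left(T_i+2^{-ci}\right).
\]
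By \eqref{tail}, there is $i_\eta$ such that $\xi\le\min\{\xi_\eta,1/N\}$ and $J\ge2l$ for $i\ge i_\eta$. Proposition \ref{p:sum}, Lemma \ref{l:top} and \eqref{block} then give
\[
\sum_{l\le j\le J/2}\mathcal E_{I+j}\le C\eta T_i+C2^{-ci}.
\]
Set $k:=l+1$ and enlarge $i_\eta$, so that $I+J/2\geq\lceil bi\rceil+k$. Then
\[
T_{i+k}\le T_{\lceil bi\rceil+k}+C\eta T_i+C2^{-ci}\qquad\text{for }i\ge i_\eta .
\]
Let $X_i:=\sup_{n\ge i}(n/i)^\varepsilon T_n$. By \eqref{tail}, $X_i\le Ci^{-\varepsilon}$. Iterate the last inequality along the map $i\mapsto\lceil bi\rceil$. The $s$-th iterate $i_s$ satisfies $T_{i_s}\le b^{-s\varepsilon}X_i$, and therefore
\[
T_{i+k}\le C_2\eta X_i+C2^{-ci}\qquad\text{for }i\ge i_\eta .
\]
For $n\ge i$ we have $(n+k)/(i+k)\le n/i$ and $(n/i)^\varepsilon X_n\le X_i$. Hence
\[
X_{i+k}\le C_2\eta X_i+C2^{-ci}\qquad\text{for }i\ge i_\eta .
\]
We now fix $\eta=1/(2C_2)$, with $C_2\geq1$. Then $X_i$, and so $T_i$, decays geometrically. The theorem follows from \eqref{sup} and \eqref{growth}.
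\end{proof}

\section{Structure of the singular set}\label{s:str}

Given the uniform estimates above, we conclude as in \cite{C98}.

\begin{proof}[Proof of Theorem \ref{t3}]
Let $x_1,x_2\in\Sigma$, with $0<r:=|x_1-x_2|\le1/8$, and set $P_i:=p_{x_i}(\cdot-x_i)$. By Theorem \ref{t1}, $|P_1-P_2|\le Cr^2|\log r|^{-\varepsilon}$ in $B_r(x_1)$. Therefore
\begin{equation}\label{whit}
|D^j(P_1-P_2)(x_1)|\le Cr^{2-j}|\log r|^{-\varepsilon},\qquad j=0,1,2 .
\end{equation}
So the estimate of Theorem \ref{t1} passes to any limit point of $\Sigma$ in $B_{1/2}$, with a nonzero quadratic form. The contact set has density zero at such a point. Hence $\Sigma$ is closed in $B_{1/2}$.

Let $x_0\in\Sigma_k$. By \eqref{whit} and Whitney's extension theorem \cite[Chapter VI]{S}, there is $f\in\mathcal C^2(\R^d)$ whose Hessian has modulus of continuity $C|\log r|^{-\varepsilon}$ and such that
\[
Df(x)=0,\qquad D^2f(x)=D^2p_x\qquad\text{for }x\in\Sigma\text{ near }x_0 .
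\]
The matrix $D^2f(x_0)$ has rank $d-k$. Apply the implicit function theorem to $d-k$ components of $Df$ with independent gradients at $x_0$. This gives the first assertion.

The set $\Sigma_{d-1}$ is closed in $B_{1/2}$, because $x\mapsto D^2p_x$ is continuous and does not vanish. On this set, Theorem \ref{t2} gives \eqref{whit} with $r^\mu$ in place of $|\log r|^{-\varepsilon}$. The same argument proves the second assertion.
\end{proof}

\begin{Remark}[General obstacles]
Let $F(\cdot,x)$ be convex and elliptic, with $|F(M,x)-F(M,y)|\le K|x-y|^\gamma(1+|M|)$. Let $v$ solve $\min\{-F(D^2v,x),v-\varphi\}=0$, where $\varphi\in\mathcal C^{2,\gamma}(\overline B_1)$ and $f(x):=-F(D^2\varphi(x),x)\ge c>0$. Then $u=v-\varphi$ solves \eqref{main} for the operator
\[
1+f(x)^{-1}F(M+D^2\varphi(x),x).
\]
This operator satisfies A\ref{a1}, with new ellipticity constants, and A\ref{a2} at every point. So the three theorems apply to $v-\varphi$.
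\end{Remark}

\begin{Remark}[The role of A\ref{a2}]
Theorem \ref{t1} is false if A\ref{a2} is dropped. Let $P$ be Cartan's cubic in $\R^5$, normalized so that $|P|\le|x|^3$. By \cite{NTV}, $P/|x|$ solves an elliptic equation $F_5(D^2v)=0$. The function $u=P/|x|+2|x|^2$ then solves \eqref{main} with
\[
F(M)=1+F_5(M-4I)/|F_5(-4I)| .
\]
Its contact set is the origin. It is its own blow-up there, and it is not a polynomial.
\end{Remark}

\end{document}
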